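\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\setlist[itemize]{leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{{\rm e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fS}{{\mathfrak S}}
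\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hgt}{ht}
\renewcommand{\Re}{\operatorname{Re}}

\title[A local limit theorem for the Stern sequence]{A local limit theorem for the Stern sequence\\ at the scale of individual integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the law of the Stern diatomic sequence on its $N$-th row, with an exponentially small error in total variation. To first order it is a log-normal law weighted by $\varphi(q)/q$. This refines the central limit theorem of Bettin, Drappeau and Spiegelhofer down to individual integers. The result extends to large deviations, and gives the asymptotic multiplicity of almost every integer between $\e^{\varepsilon N}$ and $1.539^N$. The proof combines the circle method with twisted transfer operators.
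\end{abstract}

\maketitle

\section{Introduction}

Stern's diatomic sequence is given by
$$ s(0)=0,\qquad s(1)=1,\qquad s(2n)=s(n),\qquad s(2n+1)=s(n)+s(n+1). $$
Its $N$-th row consists of the terms with index in $\cI_N=\Z\cap[2^N,2^{N+1})$, which are the denominators of the $N$-th Stern--Brocot sequence. Thus the multiplicity
$$ r_N(q)=\#\{n\in\cI_N:\ s(n)=q\} $$
also counts the reduced fractions $a/q\in[0,1)$ whose partial quotients add up to at most $N+1$ (see \cite[Section~2]{KS}). Let $\bS_N=s(n)$ with $n$ uniform in $\cI_N$, so that $\mathbb P[\bS_N=q]=2^{-N}r_N(q)$.

Bettin, Drappeau and Spiegelhofer \cite[Theorem~1.1]{BDS} proved that $\log\bS_N$ is asymptotically normal, with mean $\alpha N$, variance $\sigma^2N$ and speed of convergence $N^{-1/2}$. Here $\alpha\approx0.3962$ and $\sigma\approx0.1489$. Since $\bS_N$ is a coefficient of a random product of matrices, their theorem belongs to a general theory, which now includes local limit theorems \cite{DKW}, a first-order Edgeworth expansion \cite{XGL1} and precise large deviations \cite{XGL2}. These results concern the logarithm of the coefficient, and their windows contain exponentially many integers. On the arithmetic side, Reznick \cite{Reznick} found the distribution of $s(n)$ to a fixed modulus.

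Our first result describes the integer $\bS_N$ itself. Put
$$ \fS(q)=\frac{\pi^2}{6}\,\frac{\varphi(q)}q,\qquad x_q=\frac{\log q-\alpha N}{\sigma\sqrt N}. $$

\begin{theorem}\label{th:llt}
We have
$$ \sum_{q\geq1}\bigg|\mathbb P[\bS_N=q]-\frac{\fS(q)}q\,\frac{\e^{-x_q^2/2}}{\sigma\sqrt{2\pi N}}\bigg|\ll\frac1{\sqrt N}. $$
More generally, there are polynomials $P_0=1,P_1,P_2,\dotsc$ such that for every $k\geq0$,
$$ \sum_{q\geq1}\bigg|\mathbb P[\bS_N=q]-\frac{\fS(q)}q\,\frac{\e^{-x_q^2/2}}{\sigma\sqrt{2\pi N}}\sum_{j=0}^k\frac{P_j(x_q)}{N^{j/2}}\bigg|\ll_kN^{-(k+1)/2}. $$
\end{theorem}

To leave the central range, consider the moments and their growth rate,
$$ Z_N(z)=\sum_{n\in\cI_N}s(n)^z,\qquad \Lambda(\tau)=\lim_{N\to\infty}\frac{\log Z_N(\tau)}N\quad(\tau\in\R). $$
In a complex neighbourhood of $(-2,\infty)$ one has $Z_N(z)\sim\e^{N\Lambda(z)+V(z)}$, with $\Lambda$ and $V$ holomorphic (Proposition~\ref{prop:dominant}). Let
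\begin{equation}\label{eq:betastar}
\beta_*=\min_{\tau>-3/2}\frac{\Lambda(\tau)}{\tau+3/2}.
\end{equation}
We will see that the minimum is attained at a single point $\tau_*\in(2,4)$, and that
$$ 0.4316<\beta_*<0.4325. $$

\begin{theorem}\label{th:mult}
Let $0<\beta_1<\beta_2<\beta_*$. There is $c>0$ such that, for $N$ large and $\e^{\beta_1N}\leq X\leq\e^{\beta_2N}$, all but $O(X^{1-c})$ integers $q\in[X,2X]$ satisfy
\begin{equation}\label{eq:mult}
r_N(q)=\frac{\fS(q)}{q^{1+\tau}}\,\frac{\e^{N\Lambda(\tau)+V(\tau)}}{\sqrt{2\pi N\Lambda''(\tau)}}\Big(1+O\Big(\frac1N\Big)\Big),
\end{equation}
where $\tau=\tau_q>-2$ is defined by $\Lambda'(\tau)=(\log q)/N$. The constants depend only on $\beta_1,\beta_2$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item Theorem~\ref{th:llt} gives an expansion of $\mathbb P[\bS_N\in\mathcal A]$ to all orders, uniformly over all sets $\mathcal A$ of integers. The central limit theorem corresponds to half-lines $\mathcal A$.
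\item By Theorem~\ref{th:mult}, the $N$-th row contains all but an exponentially small proportion of the integers up to $1.539^N$. Numerically, the number of its distinct values seems to grow roughly like $2^{2N/3}\approx1.587^N$ \cite{OEIS}. It also follows that almost every $q$ is the denominator of a reduced fraction whose partial quotients have sum at most $2.32\log q$.
\item We do not remove the exceptional set, and we do not expect $\beta_*$ to be optimal. See Section~\ref{sec:threshold}.
\end{itemize}
\end{remark}

Both theorems follow from a weighted estimate with an exponential saving. Note that $r_N(q)=0$ for $q>2^N$.

\begin{theorem}\label{th:main}
Let $-2<\tau<\tau_*$, let $\eta>0$ be small enough, and put
$$ M_N(x)=\frac1{2\pi i}\int_{\tau-i\eta}^{\tau+i\eta}\e^{N\Lambda(z)+V(z)}x^{-z-1}\dd z. $$
Then for some $c=c(\tau,\eta)>0$,
$$ \sum_{q\leq2^N}q^\tau\,\big|r_N(q)-\fS(q)M_N(q)\big|\ll\e^{(\Lambda(\tau)-c)N}. $$
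\end{theorem}

For $\tau=0$ this gives the law of $\bS_N$ to within $O(\e^{-cN})$ in total variation.

\section{Overview}

Let $A_0=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $A_1=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, and let $\cW_n$ be the set of products of $n$ of these matrices, which we call words. On $\R^2$ we use the norm $|v|=|v_1|+|v_2|$, and we put $v_0=(0,1)^T$ and $\1=(1,1)^T$. The $N$-th row is the list of the numbers $v_0^Tw\1$ with $w\in\cW_N$ \cite[Section~2]{BDS}. Transposition permutes $\cW_N$, so
\begin{equation}\label{eq:words}
r_N(q)=\#\{w\in\cW_N:\ |wv_0|=q\}.
\end{equation}

This is a local-global problem of the kind studied by Bourgain and Kontorovich \cite{BK}. They showed that almost every admissible integer is a denominator with partial quotients in a given finite alphabet, when the associated Cantor set has dimension $\delta>0.984$. Frolenkov and Kan \cite{FK}, Huang \cite{Huang} and Kan \cite{Kan5,Kan21} lowered the threshold, to $0.7807\ldots$ for almost all integers and to $0.7748\ldots$ for a positive proportion. Magee, Oh and Winter \cite{MOW} obtained a power saving for the exceptional set. In our problem the length of the words is prescribed and the generators are parabolic. Moreover, we must account for nearly all the words, and not only for a convenient subset.

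\subsection{The threshold $\beta_*$, and a heuristic}\label{sec:threshold}

For $\tau>-2$ put
\begin{equation}\label{eq:delta}
\lambda=\e^{\Lambda(\tau)},\qquad \beta=\Lambda'(\tau),\qquad \delta=\delta(\tau)=\frac{\Lambda(\tau)-\tau\beta}{2\beta}.
\end{equation}
The number $\delta$ plays the part of the dimension. For instance $\delta(0)=\log2/(2\alpha)\approx0.8747$ is the dimension of the Minkowski measure. Our method requires $\delta>3/4$.

\begin{proposition}\label{prop:threshold}
The function $\delta$ is strictly decreasing on $(-2,\infty)$. It equals $3/4$ at a point $\tau_*\in(2,4)$, which is the unique minimizer in \eqref{eq:betastar}. The function $\Lambda'$ maps $(-2,\tau_*)$ bijectively onto $(0,\beta_*)$, and $0.4316<\beta_*<0.4325$.
\end{proposition}

Heuristically, $Z_N(\tau)$ is dominated by about $X^{2\delta}$ words of norm about $X=\e^{\beta N}$. The vector $wv_0$ should be uniform among the nonzero vectors modulo a prime $p$. Then $p$ divides $|wv_0|$ with probability $1/(p+1)$, and the product of the resulting local densities is $\fS(q)$.

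The main term of \eqref{eq:mult} is $q^{2\delta-1+o(1)}$. Since $r_N(q)$ is an integer, \eqref{eq:mult} is false when $\delta<1/2$. We expect it to hold for almost all $q$ when $\delta>1/2$, but we have not been able to treat the range $1/2<\delta\leq3/4$. Nor do we obtain an asymptotic formula for every $q$. That would be an asymptotic analogue of Zaremba's conjecture, whose recent proof by Shkredov \cite{Shkredov} and Zhang \cite{Zhang} works with a large alphabet, that is, with $\delta$ close to $1$.

\subsection{Outline of the proof}

We cut the words into boundedly many blocks and discard those in which some block has an atypical norm. This is harmless in $\ell^1$, and leaves a product set similar to the ensembles of \cite{BK}. To this set we apply the circle method.

On the major arcs we use transfer operators twisted by congruence representations, as in \cite{BGS,MOW}. One long central block provides all the cancellation needed there. Bounded frequencies are handled by Selberg's theorem. For large frequencies we need an estimate of Dolgopyat type \cite{Dolgopyat,BV}. As $\delta$ is large, it follows from a mean square argument, akin to the volume bound in the fractal uncertainty principle \cite{DZ}.

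On the minor arcs we use the bilinear structure of \cite{BK}, with a splitting into four factors as in \cite{Kan5}. We apply the large sieve on $(\R/\Z)^2$ at the mean spacing of the rational points. These points form clusters, and we compensate by weighting each point with the inverse height of a lattice. We then show that the height is small on average, in the spirit of \cite{EM}. This is how we reach $3/4$.

Sections~\ref{sec:operator} and~\ref{sec:spectral} are devoted to the transfer operator, and Sections~\ref{sec:major} and~\ref{sec:minor} to the major and minor arcs. The theorems are deduced in Section~\ref{sec:proofs}. Proposition~\ref{prop:threshold} is proved in Section~\ref{sec:constant}, independently of the circle method.

We write $e(x)=\e^{2\pi ix}$. The letters $c,C$ denote positive constants that may vary. Constants may depend on $\tau$, on $\eta$, and on a small parameter $\rho$ introduced below. The exception is a symbol $O(\rho\,\cdots)$, whose implied constant depends only on $\tau$.

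\section{Words and transfer operators}\label{sec:operator}

Let $\Delta=\{(x,1-x)^T:0\leq x\leq1\}$, identified with $[0,1]$. A word acts on $\Delta$ by $w\cdot x=wx/|wx|$. Let $\mathbf c(w)=w^T\1=(c_1,c_2)^T$ be the vector of column sums of $w$. The operator norm of $w$ is $\|w\|=\max(c_1,c_2)$.

\begin{lemma}\label{lem:words}
Let $w$ range over $\cW_n$.
\begin{enumerate}[label=(\roman*)]
\item If $v$ has nonnegative entries, then $|wv|=\langle\mathbf c(w),v\rangle$ and $\frac1{n+1}\|w\||v|\leq|wv|\leq\|w\||v|$.
\item The map $x\mapsto w\cdot x$ has derivative $|wx|^{-2}$. The intervals $w\cdot\Delta$ cover $\Delta$ and have disjoint interiors. Their lengths satisfy $\|w\|^{-2}\leq1/(c_1c_2)=|w\cdot\Delta|\leq1/(n+1)$.
\item The maps $w\mapsto wv_0$ and $w\mapsto\mathbf c(w)$ are injective, and their values are primitive vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
Appending a letter replaces one of $c_1,c_2$ by $c_1+c_2$. Hence their ratio is at most $n+1$, and $c_1c_2\geq c_1+c_2-1\geq n+1$. The derivative is computed from $\det w=1$, and the tiling follows by induction from the case $n=1$. For (iii), note that $w\cdot v_0$ is the left endpoint of $w\cdot\Delta$, and that the direction of $\mathbf c(w)$ is interior to $w^T\cdot\Delta$.
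\end{proof}

The intervals $w\cdot\Delta$ are the Stern--Brocot intervals. By \cite[Theorem~1.1]{KS} (see also \cite{PS}), the pressure $\lim\frac1n\log\sum_w|w\cdot\Delta|^\theta$ exists and is a convex, non-increasing, differentiable function of $\theta\in\R$. It is real-analytic for $\theta<1$ and zero for $\theta\geq1$. By Lemma~\ref{lem:words}, its value at $\theta=-\tau/2$ is $\Lambda(\tau)$. As $\Lambda(0)=\log2$, analyticity and convexity give
\begin{equation}\label{eq:KS}
\Lambda=\Lambda'=0\ \text{ on }(-\infty,-2],\qquad \Lambda>0,\ \Lambda'>0\ \text{ on }(-2,\infty).
\end{equation}

Let $z=\tau+it$, and let $\pi$ be a unitary representation of $\SL_2(\Z)$ on a finite-dimensional space $E$. For $\cU\subset\cW_n$ and Lipschitz $f:\Delta\to E$, define
$$ \LL_\cU f(x)=\sum_{w\in\cU}|wx|^z\pi(w)^{-1}f(w\cdot x),\qquad \|f\|_t=\|f\|_\infty+\frac{\Lip f}{1+|t|}. $$
Then $\LL_\cU\LL_{\cU'}=\LL_{\cU'\cU}$. We put $\LL=\LL_{\cW_1}$, so that $Z_N(z)=\LL^N1(v_0)$ when $\pi$ is trivial. The derivative of $\log|wx|$ is at most $n$ in absolute value, whence
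\begin{equation}\label{eq:LY0}
\Lip(\LL_\cU f)\leq\Lip f\,\sup_x\sum_{w\in\cU}|wx|^{\tau-2}+n|z|\,\|f\|_\infty\sup_x\sum_{w\in\cU}|wx|^\tau.
\end{equation}
In particular, uniformly in $t$ and $\pi$,
\begin{equation}\label{eq:trivial}
\|\LL_\cU\|_t\ll(n+1)^{O(1)}\sum_{w\in\cU}\|w\|^\tau.
\end{equation}

\section{Spectral estimates}\label{sec:spectral}

From now on $\tau>-2$ is fixed, and $\lambda,\beta,\delta$ are as in \eqref{eq:delta}.

\subsection{The dominant eigenvalue}

The next proposition is of a standard type. Near $z=0$, its parts (ii) and (iii) are \cite[Theorem~1.2]{BDS}.

\begin{proposition}\label{prop:dominant}
\begin{enumerate}[label=(\roman*)]
\item For $z=\tau$ and $\pi$ trivial, there is a Lipschitz function $h>0$ with $\LL h=\lambda h$. In particular $\sum_{w\in\cW_n}|wx|^\tau\asymp\lambda^n$ on $\Delta$.
\item In a complex neighbourhood of $\tau$ we have $Z_N(z)=\e^{N\Lambda(z)+V(z)}+O(\lambda^N\e^{-cN})$, where $\Lambda$ and $V$ are holomorphic, and real on the real axis.
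\item We have $\Lambda''(\tau)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{eq:trivial} and the growth of $\LL^n1(v_0)$, the spectral radius of $\LL$ on Lipschitz functions is $\lambda$. By \eqref{eq:LY0} and Hennion's theorem \cite{Hennion}, the essential spectral radius is at most $\e^{\Lambda(\tau-2)}$, which is less than $\lambda$ by \eqref{eq:KS}. Pringsheim's theorem, applied at $v_0$, now shows that $\sum_n\zeta^{-n-1}\LL^n1$ has a pole at $\zeta=\lambda$. Its leading Laurent coefficient is a nonzero eigenfunction $h\geq0$. If $h(x)=0$, then $h$ vanishes at all the points $w\cdot x$, which are dense. So $h>0$.

(ii) Put $\KK f=\LL(hf)/(\lambda h)$. Then $\KK^nf(x)=\sum_{w\in\cW_n}p_w(x)f(w\cdot x)$, where the weights
$$ p_w(x)=\frac{|wx|^\tau h(w\cdot x)}{\lambda^nh(x)} $$
are positive and sum to $1$. Suppose $\KK f=\zeta f$ with $|\zeta|=1$, and let $x$ maximize $|f|$. Then $f(w\cdot x)=\zeta^nf(x)$ for all $w\in\cW_n$. These points are $\frac1{n+1}$-dense, so $f$ is constant. There is no Jordan block, since $\KK$ does not increase $\|\cdot\|_\infty$. Thus $\lambda$ is a simple dominant eigenvalue, and $\lim\lambda^{-n}\LL^n1(v_0)>0$ by (i). Analytic perturbation \cite[Chapter~VII]{Kato} gives (ii), along with a holomorphic family of eigenfunctions $h_z$.

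(iii) Let $g_i(z,x)=z\log|A_ix|+\log h_z(A_i\cdot x)-\log h_z(x)-\Lambda(z)$, so that $\e^{g_0}+\e^{g_1}=1$. Differentiate twice at $z=\tau$ and integrate against a stationary probability measure $\nu$ of $\KK$. This gives
$$ \Lambda''(\tau)=\int\sum_{i=0,1}p_{A_i}(x)\,\big(\partial_zg_i(\tau,x)\big)^2\dd\nu(x). $$
The measure $\nu$ charges every $w\cdot\Delta$, so it has full support. Since $A_1v_0=v_0$, we have $\partial_zg_1(\tau,v_0)=-\beta\neq0$. Hence the integral is positive.
\end{proof}

For general $t$ and $\pi$ we keep the definition $\KK f=\LL(hf)/(\lambda h)$. This operator still does not increase $\|\cdot\|_\infty$. Applying \eqref{eq:LY0} for one large $n$ and iterating, we get, uniformly in $t$ and $\pi$,
\begin{equation}\label{eq:LY}
\Lip(\KK^nf)\leq C\e^{-cn}\Lip f+C(1+|t|)\|f\|_\infty,\qquad \|\LL^n\|_t\ll\lambda^n.
\end{equation}

Given a small $\rho>0$, call a word \emph{typical} if it lies in
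$$ \cT_n=\{w\in\cW_n:\ |\log\|w\|-\beta n|\leq\rho n\}. $$
Proposition~\ref{prop:dominant}(i) at $\tau\pm\varepsilon$, the expansion $\Lambda(\tau\pm\varepsilon)=\Lambda(\tau)\pm\varepsilon\beta+O(\varepsilon^2)$ and Markov's inequality give
\begin{equation}\label{eq:chernoff}
\sum_{w\in\cW_n\smallsetminus\cT_n}\|w\|^\tau\ll\lambda^n\e^{-cn}.
\end{equation}

\subsection{Uniform contraction}

For $m\geq2$, let $\pi_m$ be the representation $\pi_m(w)\chi(y)=\chi(w^{-1}y)$ on the functions of mean zero on the primitive vectors of $(\Z/m\Z)^2$, with the $\ell^2$ norm. We use Selberg's theorem \cite{Selberg} in the following form \cite[Sections~4.3 and~4.4]{Lubotzky}. There is an absolute $\varepsilon_0>0$ such that, if a unitary representation $\pi$ factors through some $\SL_2(\Z/m\Z)$ and has no nonzero invariant vector, then
\begin{equation}\label{eq:selberg}
\max_{i=0,1}\|\pi(A_i)\xi-\xi\|\geq\varepsilon_0\|\xi\|\qquad\text{for all }\xi.
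\end{equation}

\begin{proposition}\label{prop:gap}
Suppose $\delta>3/4$, and let $\eta>0$. Then
$$ \|\LL^n\|_t\ll(1+|t|)^{1/2}\lambda^n\e^{-cn} $$
uniformly in the following two cases: {\rm(a)} $\pi$ is trivial and $|t|\geq\eta$; {\rm(b)} $\pi=\pi_m$ with $m\geq2$, and $t\in\R$.
\end{proposition}

\begin{proof}
\emph{Large frequencies.} Let $T=|t|$ exceed a large constant $t_0$, and let $\pi$ be arbitrary. Put $k=\lfloor\frac2{3\beta}\log T\rfloor$ and $K=\e^{\beta k}\asymp T^{2/3}$. Then $\lambda^k=K^{2\delta+\tau}$ and $\#\cT_k\leq K^{2\delta+O(\rho)}$. For $w\in\cT_k$ we have $|wx|=K^{1+O(\rho)}$ on $\Delta$, and $|w\cdot\Delta|=K^{-2+O(\rho)}$. So a function with $\|\cdot\|_t\ll1$ varies by $O(T^{-1/4})$ on $w\cdot\Delta$, if $\rho$ is small.

Let $\|f\|_t\leq1$ and $F=\lambda^{-k}\LL^kf$, so that $\|F\|_t\ll1$. By the preceding remark and \eqref{eq:chernoff}, we have $F=F_0+O(T^{-c})$, where
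$$ F_0(x)=\lambda^{-k}\sum_{w\in\cT_k}|wx|^z\xi_w $$
for some constant vectors $\xi_w$ of norm at most $1$. For distinct $w,w'\in\cT_k$, the derivative of $\log(|wx|/|w'x|)$ is $d/(|wx||w'x|)$, where $d=\det(\mathbf c(w),\mathbf c(w'))\neq0$. The function $(|wx||w'x|)^{\tau+1}$ has at most two intervals of monotonicity, so integration by parts gives
$$ \int_\Delta|wx|^z|w'x|^{\bar z}\dd x\ll\frac{K^{2\tau+2+O(\rho)}}{T|d|}. $$
Given $w$ and $d$, the vector $\mathbf c(w')$ is determined modulo $\Z\mathbf c(w)$, which leaves $K^{O(\rho)}$ choices for $w'$. Each diagonal term is $K^{2\tau+O(\rho)}$, and $K^2\geq T$. Therefore
$$ \int_\Delta\|F_0(x)\|^2\dd x\ll K^{2-2\delta+O(\rho)}/T. $$

We now apply $\lambda^{-k}\LL^k$ again. By the same remark, \eqref{eq:chernoff} and Cauchy--Schwarz,
\begin{align*}
\|\lambda^{-k}\LL^kF\|_\infty&\ll T^{-c}+K^{-2\delta+O(\rho)}\sum_{w\in\cT_k}\min_{w\cdot\Delta}\|F_0\|\\
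&\ll T^{-c}+K^{1-\delta+O(\rho)}\Big(\int_\Delta\|F_0\|^2\Big)^{1/2}\ll T^{-c}+K^{2-2\delta+O(\rho)}T^{-1/2}.
\end{align*}
The last term is $\ll T^{-1/6+O(\rho)}$. A third application, together with \eqref{eq:LY}, gives $\|\lambda^{-3k}\LL^{3k}\|_t\leq T^{-c'}$ for some $c'\in(0,\frac12]$, if $t_0$ is large. Hence
$$ \|\lambda^{-n}\LL^n\|_t\ll T^{-c'\lfloor n/3k\rfloor}\ll T^{1/2}\e^{-cn}. $$

\emph{Bounded frequencies.} Let $|t|\leq t_0$. Use the norm $\|f\|'=\max(\|f\|_\infty,\Lip f/C_0)$, where $C_0=2C(1+t_0)$ with $C$ as in \eqref{eq:LY}. For large $n$ we have $\Lip(\KK^nf)\leq\frac34C_0\|f\|'$. So it is enough to find $n$ and $\varepsilon>0$ such that $\|\KK^nf\|_\infty\leq(1-\varepsilon)\|f\|'$ in cases (a) and (b). This inequality then persists for larger $n$.

Suppose there are no such $n,\varepsilon$. For each $j$, take $n=2j+1$, and choose $t,\pi,x$ and $f$ with $\|f\|'\leq1$ such that $\xi^*=\KK^nf(x)$ satisfies
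$$ 1-\|\xi^*\|^2\leq j^{-1}\min_{w\in\cW_n,\,y\in\Delta}p_w(y). $$
The vectors $\xi_w=|wx|^{it}\pi(w)^{-1}f(w\cdot x)$ have norm at most $1$ and weighted mean $\xi^*$. Thus $\sum_wp_w(x)\|\xi_w-\xi^*\|^2\leq1-\|\xi^*\|^2$, and $\xi_w=\xi^*+o(1)$ uniformly in $w$ as $j\to\infty$.

Fix $u\in\cW_j$ ending with $A_0A_1$. Its column sums satisfy $1\leq c_1/c_2\leq2$. The function $f$ is constant on $u\cdot\Delta$ up to $o(1)$. Put $\xi=\pi(u)^{-1}f(u\cdot v_0)$, so that $\|\xi\|=1+o(1)$. Let $l\in\{1,2\}$ and $a,a'\in\cW_l$. Comparing $\xi_{uab}$ with $\xi_{ua'b}$, we find
\begin{equation}\label{eq:almost}
\pi(a'a^{-1})\xi=\Big(\frac{|ua'y|}{|uay|}\Big)^{it}\xi+o(1)
\end{equation}
for $y=b\cdot x$ and every $b\in\cW_{j+1-l}$. These points are $o(1)$-dense and the phase is uniformly Lipschitz, so \eqref{eq:almost} holds uniformly for $y\in\Delta$.

The left side of \eqref{eq:almost} does not depend on $y$. But $\log(|uA_1y|/|uA_0y|)$ runs from $-\log(1+c_1/c_2)$ to $\log(1+c_2/c_1)$, a range of length at least $\log4$. This forces $t=o(1)$. So for large $j$ we are in case (b), and the phases in \eqref{eq:almost} are $1+o(1)$.

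Put $B=A_1A_0^{-1}$ and $J=A_0B^{-1}$. These matrices have traces $1$ and $0$, so $B^3=J^2=-I$. Also $A_0=JB$ and $A_1=BJB$. By \eqref{eq:almost}, the vector $\xi$ is fixed up to $o(1)$ by $B$, hence by $J^2$, and by
$$ (A_0A_1)(A_0A_0)^{-1}=JBJ^{-1}=J^{-1}BJ. $$
Therefore $\xi_\pm=\xi\pm\pi(J)\xi$ satisfy $\pi(B)\xi_\pm=\xi_\pm+o(1)$ and $\pi(J)\xi_\pm=\pm\xi_\pm+o(1)$.

Let $\sgn$ be the sign character of $\SL_2(\Z/2\Z)\simeq S_3$. It equals $1$ at $B$, and $-1$ at $J$ and $A_1$. The group $\SL_2(\Z)$ is transitive on primitive vectors modulo $m$, and $A_1$ fixes $v_0$. So neither $\pi_m$ nor $\pi_m\otimes\sgn$ has a nonzero invariant vector. Applying \eqref{eq:selberg} to these two representations gives $\xi_+=o(1)$ and $\xi_-=o(1)$, which contradicts $\|\xi\|=1+o(1)$.
\end{proof}

\section{Typical words and the major arcs}\label{sec:major}

In this section and the next, $\delta>3/4$ and $N$ is large. We fix $\eta$ so small that Proposition~\ref{prop:dominant}(ii) holds for $|z-\tau|\leq2\eta$. The parameter $\rho$ is small in terms of $\tau$ only.

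\subsection{The set $\Omega$}

Let $n_0=\lfloor\rho N\rfloor$. By Proposition~\ref{prop:gap}, \eqref{eq:trivial} and \eqref{eq:chernoff}, there is $c_0\in(0,\rho]$ such that, with $H=\e^{c_0N}$,
\begin{equation}\label{eq:central}
\|\LL_{\cT_{n_0}}\|_t\ll(1+|t|)^{1/2}\lambda^{n_0}H^{-8}\qquad\text{in cases (a) and (b).}
\end{equation}
Divide the $N$ positions of a word into consecutive \emph{blocks}. One block, of length $n_0$, is placed in the middle. All the others have length between $\frac\rho2\log H$ and $\rho\log H$. The number of blocks is bounded. Let $\Omega\subset\cW_N$ be the set of words whose subword on every block is typical. By Lemma~\ref{lem:words}(i) and \eqref{eq:chernoff},
\begin{equation}\label{eq:prune}
\sum_{w\in\cW_N\smallsetminus\Omega}|wv_0|^\tau\ll\lambda^N\e^{-cN}.
\end{equation}
Define $r^\flat(q)=\#\{w\in\Omega:|wv_0|=q\}$ and
$$ Z^\flat(z,\theta)=\sum_qr^\flat(q)q^ze(q\theta),\qquad M^\flat(x)=\frac1{2\pi i}\int_{\tau-i\eta}^{\tau+i\eta}Z^\flat(z,0)x^{-z-1}\dd z. $$

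Fix a smooth $\psi\geq0$, supported in $[\frac12,2]$, with $\sum_{j\geq0}\psi(x/2^j)=1$ for $x\geq1$. For $1\leq X\leq2^N$, put
$$ \cE(\theta)=\sum_q\psi(q/X)r^\flat(q)e(q\theta),\qquad G(x)=\psi(x/X)M^\flat(x),\qquad \cZ=\lambda^NX^{-\tau}. $$

\subsection{The major arcs}

A star on a sum over $a$ modulo $m$ restricts it to $(a,m)=1$.

\begin{proposition}\label{prop:major}
For every integer $q\geq1$,
$$ \sum_{m\leq H}\ \sideset{}{^*}\sum_{a\bmod m}\int_{|\theta-a/m|\leq H/X}\cE(\theta)e(-q\theta)\dd\theta=\fS(q)G(q)+O\Big(\frac{d(q)\cZ}{XH}\Big), $$
where $d(q)$ is the number of divisors of $q$.
\end{proposition}

\begin{proof}
Let $m\leq H$ and $(a,m)=1$. There are $\varphi_2(m)=m^2\prod_{p\mid m}(1-p^{-2})$ primitive vectors modulo $m$. By M\"obius inversion, the function $\chi(y)=e(a(y_1+y_2)/m)$ has mean $\mu(m)/\varphi_2(m)$ on them. Regard $\chi$ as a constant map on $\Delta$ with values in the permutation representation. Then $Z^\flat(z,a/m)$ is the value of the function $\LL_\Omega\chi(v_0)$ at $v_0\bmod m$.

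Split $\chi$ into its mean and a vector of $\pi_m$ of norm at most $m$. Use \eqref{eq:central} for the central block, and \eqref{eq:trivial} on each side of it. For all $t\in\R$, this gives
\begin{equation}\label{eq:twisted}
Z^\flat\Big(z,\frac am\Big)=\frac{\mu(m)}{\varphi_2(m)}\,\1_{|t|\leq\eta}\,Z^\flat(z,0)+O\big((1+|t|)^{1/2}\lambda^NH^{-6}\big).
\end{equation}
For $|\theta|\leq H/X$, Mellin inversion gives $\psi(x/X)e(x\theta)=\frac1{2\pi}\int_\R W(t)x^z\dd t$, where
$$ W(t)=\int_0^\infty\psi(x/X)e(x\theta)x^{-z-1}\dd x\ll X^{-\tau}\min(1,H^2/t^2). $$
Integrating \eqref{eq:twisted} against $W(t)/2\pi$, we get
$$ \cE\Big(\frac am+\theta\Big)=\frac{\mu(m)}{\varphi_2(m)}\widehat G(\theta)+O(\cZ H^{-4}),\qquad \widehat G(\theta)=\int G(x)e(x\theta)\dd x. $$
The arcs have total length $O(H^3/X)$, so the error term is acceptable. Since $G''\ll\cZ X^{-3}$, we have $\widehat G(\theta)\ll\cZ(X\theta)^{-2}$, and so
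$$ \int_{|\theta|\leq H/X}\widehat G(\theta)e(-q\theta)\dd\theta=G(q)+O\Big(\frac{\cZ}{XH}\Big),\qquad G(q)\ll\frac\cZ X. $$
The sum over $a$ produces the Ramanujan sum $c_m(q)$, with $|c_m(q)|\leq(m,q)$. We have $\sum_{m\geq y}(m,q)m^{-2}\ll d(q)/y$ for $y\geq1$, and
$$ \sum_{m\geq1}\frac{\mu(m)c_m(q)}{\varphi_2(m)}=\prod_{p\mid q}\frac p{p+1}\prod_{p\nmid q}\frac{p^2}{p^2-1}=\fS(q). $$
The proposition follows.
\end{proof}

\section{The minor arcs}\label{sec:minor}

Let $\fm\subset\R/\Z$ be the complement of the arcs in Proposition~\ref{prop:major}.

\begin{proposition}\label{prop:minor}
We have $\int_\fm|\cE(\theta)|^2\dd\theta\ll\cZ^2X^{-1}H^{-c}$.
\end{proposition}

We may assume that $\cE$ is not identically zero. Then
\begin{equation}\label{eq:X}
\log X=\beta N+O(\rho N).
\end{equation}
By Dirichlet's theorem, each $\theta\in\fm$ has the form $a/m+y/X$ with $(a,m)=1$, $m\leq\sqrt X$ and $|y|\leq\sqrt X/m$. Moreover $\max(m,|y|)>H$. So $\fm$ is covered by $O(N^2)$ sets
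$$ \fm(Q,T)=\Big\{\frac am+\frac yX:\ (a,m)=1,\ Q\leq m<2Q,\ T\leq1+|y|<2T\Big\}, $$
where $Q,T\geq1$ are powers of $2$ and $R=QT$ satisfies $H/2\leq R\leq2\sqrt X$.

Fix $Q$ and $T$. Write $A\lesssim B$ if $A\leq R^{O(\rho)}B$ for large $N$, and $A\approx B$ if $A\lesssim B\lesssim A$. Every fixed power of $N$ is $\lesssim1$. We will prove
\begin{equation}\label{eq:goal}
\int_{\fm(Q,T)}|\cE(\theta)|^2\dd\theta\lesssim\frac{\cZ^2}X\big(Q^{3-4\delta}T^{2-3\delta}+R^{-1}\big).
\end{equation}
As $\delta>3/4$, this implies Proposition~\ref{prop:minor} once $\rho$ is small in terms of $\tau$.

\subsection{Splitting the words}

Let $\bP$ be the probability measure on $\Omega$ under which the blocks are independent, and each typical word $w'$ on a block has probability proportional to $\|w'\|^\tau$. By Lemma~\ref{lem:words}(i), Proposition~\ref{prop:dominant}(i) and \eqref{eq:chernoff},
\begin{equation}\label{eq:P}
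\bP(w)\approx|wv_0|^\tau\lambda^{-N}\qquad(w\in\Omega).
\end{equation}
A \emph{segment} is a possibly empty union of consecutive blocks. If it has length $n$, its \emph{size} is $\e^{\beta n}$. We use two facts, in which the implied constants depend only on $\tau$.
\begin{enumerate}[label=(S\arabic*)]
\item A segment of size $K\leq R^{O(1)}$ carries $\approx K^{2\delta}$ subwords of elements of $\Omega$. Each has norm $\approx K$ and probability $\approx K^{-2\delta}$.
\item A block at distance $O(\log R)$ from an end of the word has length $O(\rho\log R)$, and so has size $\lesssim1$.
\end{enumerate}
The first follows from the definition of $\cT_n$ and the identity $\lambda=\e^{(2\delta+\tau)\beta}$. The second is clear for the short blocks. The central block is at distance at least $N/3$ from both ends, so it is concerned only when $N=O(\log R)$.

Put $Y=Q^{3/2}T$. We cut the positions into four segments and write accordingly
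$$ w=u\,g\,k\,b, $$
in such a way that the segments of $u$, $g$ and $b$ have sizes $\approx Y$, $\approx T^{1/2}$ and $\approx Q^{1/2}$. To see that this is possible, note that $YT^{1/2}Q^{1/2}\leq R^2\leq4X$. By \eqref{eq:X}, the three required lengths have sum at most $N$ after multiplication by a factor $1-O(\rho)$. We then move the first two cuts to the left and the third to the right, up to the nearest block boundaries, and use (S2).

With $v=gkbv_0$, we have $|wv_0|=\langle\mathbf c(u),v\rangle$.

\subsection{The height of a lattice}

Let $\Gamma\subset\R^2$ be a lattice of covolume $m$, and let $\ell(\Gamma)$ be the least norm of a nonzero vector of $\Gamma$. Put $\hgt(\Gamma)=1+\sqrt m/\ell(\Gamma)$. For $D\geq1$, we recall the elementary bounds
\begin{equation}\label{eq:lattice}
\begin{aligned}
\#\{x\in\Gamma:\ |x|\leq D\sqrt m\}&\ll D^2\hgt(\Gamma),\\
\#\{x\text{ primitive in }\Gamma:\ |x|\leq D\sqrt m\}&\ll D^2.
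\end{aligned}
\end{equation}
For a primitive vector $v\in\Z^2$, the lattice $\Gamma_m(v)=\Z v+m\Z^2$ has covolume $m$.

\begin{lemma}\label{lem:height}
For $Q\leq m<2Q$, the mean of $\hgt(\Gamma_m(gkbv_0))$ under $\bP$ is $\lesssim1$.
\end{lemma}

\begin{proof}
By dyadic summation, and since $2\delta\geq1$, it suffices to show that
$$ \bP\big[\ell(\Gamma_m(v))\leq\sqrt m/L\big]\lesssim L^{-2\delta}\qquad(2\leq L\leq\sqrt m). $$
We have $|v|\geq|bv_0|\gtrsim\sqrt m$. So we may assume that $\sqrt m/L<|v|$ for every $v$, because otherwise $L\lesssim1$.

Suppose that the event holds, and let $x$ be a shortest nonzero vector of $\Gamma_m(v)$. Let $\gamma_j$ be the product of the $j$ leftmost blocks of $gkb$, and let $K_j$ be the size of its segment. The lattice $\Gamma^{(j)}=\gamma_j^{-1}\Gamma_m(v)=\Gamma_m(\gamma_j^{-1}v)$ depends only on the blocks to the right of $\gamma_j$. The vector $x_j=\gamma_j^{-1}x$ is primitive in it.

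Let $j$ be the first index with $|x_j|\geq\sqrt m$ or $K_j\geq Q$. Such an index exists. Otherwise the last $x_j$ would be a primitive vector of $\Gamma_m(v_0)=m\Z\times\Z$ of norm less than $m$. It would then be $\pm v_0$, giving $x=\pm v$, which we have excluded.

We have $j\geq1$. By minimality, (S2) applies to all the blocks of $\gamma_j$, so $|x_j|\lesssim\sqrt m$ and $K_j\lesssim Q$. Moreover,
\begin{equation}\label{eq:contract}
K_j\gtrsim L\qquad\text{and}\qquad\frac{|x|}{K_j|x_j|}\lesssim L^{-2}.
\end{equation}
Indeed, if $|x_j|\geq\sqrt m$, then $L\leq|x_j|/|x|\leq\|\gamma_j^{-1}\|\lesssim K_j$. If $K_j\geq Q$, we use $|x_j|\geq1$ and $L\leq\sqrt m$.

Now $|\langle\mathbf c(\gamma_j),x_j\rangle|=|\langle\1,x\rangle|\leq|x|$. By \eqref{eq:contract}, the direction of $\mathbf c(\gamma_j)$ therefore lies in a subinterval of $\Delta$ of length $\lesssim L^{-2}$, determined by $x_j$. Write $\gamma_j=\gamma'\gamma''$, where $\gamma''$ occupies the longest terminal segment of size at most $L$. This segment depends only on $j$ and $L$, and has size $\approx L$ by \eqref{eq:contract} and (S2). The direction of $\mathbf c(\gamma_j)=\gamma''^T\mathbf c(\gamma')$ lies in $\gamma''^T\cdot\Delta$. As $\gamma''$ varies, these intervals have disjoint interiors and lengths $\gtrsim L^{-2}$. So $j$ and $x_j$ leave $\lesssim1$ possibilities for $\gamma''$.

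There are $O(1)$ values of $j$. Given $j$ and the blocks to the right of $\gamma_j$, there are $\lesssim1$ possibilities for $x_j$ by \eqref{eq:lattice}. The word $\gamma''$ is independent of those blocks, and takes each value with probability $\lesssim L^{-2\delta}$. This proves the bound.
\end{proof}

\subsection{Proof of \eqref{eq:goal}}

Let $\cK$ be the set of those $k$ for which $\psi(|ugkbv_0|/X)\neq0$ for some $u,g,b$. For $k\in\cK$ and all $u,g,b$, Lemma~\ref{lem:words}(i), (S1) and \eqref{eq:P} give
$$ |wv_0|\approx X,\qquad |v|\approx X/Y,\qquad \bP(w)\approx1/\cZ. $$
Hence, by (S1) and Lemma~\ref{lem:height},
\begin{equation}\label{eq:counts}
\#\cK\lesssim\cZ Y^{-2\delta}(QT)^{-\delta},\qquad \sum_{k\in\cK}\sum_{g,b}\hgt(\Gamma_m(v))\lesssim\cZ Y^{-2\delta}.
\end{equation}
Put
$$ F(\xi)=\sum_ue(\langle\mathbf c(u),\xi\rangle),\qquad \cE_0(\theta)=\sum_{k\in\cK}\sum_{g,b}F(\theta v). $$
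Writing $\psi(x)=\int\check\psi(y')e(xy')\dd y'$, we have $\cE(\theta)=\int\check\psi(y')\cE_0(\theta+y'/X)\dd y'$. Since $|\cE_0|\lesssim\cZ$ and $\check\psi$ decays rapidly, the range $|y'|>R^\rho$ contributes $O(\cZ R^{-2})$. Also $\fm(Q,T)$ has measure $O(R^2/X)$. So, with $\cY=\{y:\ T-2R^\rho\leq|y|\leq2T+R^\rho\}$, it suffices to prove
\begin{equation}\label{eq:goal2}
I:=\sum_{Q\leq m<2Q}\ \sideset{}{^*}\sum_{a\bmod m}\int_\cY\Big|\cE_0\Big(\frac am+\frac yX\Big)\Big|^2\dd y\lesssim\cZ^2Q^{3-4\delta}T^{2-3\delta}.
\end{equation}

For $k\in\cK$, define a measure $\nu_k$ on $(\R/\Z)^2$ by
$$ \int\Phi\dd\nu_k=\sum_{g,b}\ \sum_{Q\leq m<2Q}\frac1{\hgt(\Gamma_m(v))}\ \sideset{}{^*}\sum_{a\bmod m}\int_\cY\Phi\Big(\Big(\frac am+\frac yX\Big)v\Big)\dd y. $$
By Cauchy--Schwarz with weights $\hgt(\Gamma_m(v))$, and by \eqref{eq:counts},
\begin{equation}\label{eq:CS}
I\lesssim\cZ Y^{-2\delta}\sum_{k\in\cK}\int|F|^2\dd\nu_k.
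\end{equation}

\begin{lemma}\label{lem:ball}
Every ball of radius $1/Y$ has $\nu_k$-measure $\lesssim1$.
\end{lemma}

\begin{proof}
Lift the centre of the ball to $\xi\in\R^2$. If $(g,b,m,a,y)$ contributes, there is a point $\omega\in av/m+\Z^2$ with
\begin{equation}\label{eq:near}
|\omega+yv/X-\xi|\leq1/Y.
\end{equation}
Let $\mathcal R$ be the set of points $\omega$ that arise. They satisfy $|\omega-\xi|\lesssim T/Y=Q^{-3/2}$. The point $\omega$ determines $m$, which is its order modulo $\Z^2$. It also determines the lattice $\Gamma_\omega:=\Z m\omega+m\Z^2=\Gamma_m(v)$.

Fix $\omega\in\mathcal R$. To $\omega'\in\mathcal R$, of order $m'$, attach the vector $mm'(\omega-\omega')\in\Gamma_\omega$, which has norm $\lesssim\sqrt m$. This vector is congruent to $m'(m\omega)$ modulo $m$, and $m\omega$ is primitive modulo $m$. So the vector determines $m'$ modulo $m$, hence $m'\in[Q,2Q)$, and hence $\omega'$. By \eqref{eq:lattice}, $\#\mathcal R\lesssim\hgt(\Gamma_\omega)$. As this holds for every $\omega\in\mathcal R$,
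\begin{equation}\label{eq:cluster}
\sum_{\omega\in\mathcal R}\frac1{\hgt(\Gamma_\omega)}\lesssim1.
\end{equation}

It remains to count the parameters attached to one $\omega$. If $T\leq4R^\rho$, there are $\lesssim1$ words $g$ in all. Otherwise $|y|\geq T/2$, so $|yv/X|\gtrsim T/Y$, and \eqref{eq:near} confines $v/|v|$ to an interval of length $\lesssim1/T$. This direction lies in $g\cdot\Delta$, whose length is $\gtrsim1/T$. So again there are $\lesssim1$ choices for $g$.

Given $g$, the vector $bv_0$ is primitive in the lattice $(gk)^{-1}\Gamma_\omega$ and has norm $\lesssim\sqrt m$. By \eqref{eq:lattice} and Lemma~\ref{lem:words}(iii), there are $\lesssim1$ choices for $b$. Then $v$ and $\omega$ determine $a$, and \eqref{eq:near} confines $y$ to an interval of length $2X/(Y|v|)\lesssim1$. The lemma now follows from \eqref{eq:cluster}.
\end{proof}

We use the large sieve in the following form. If $F$ is a trigonometric polynomial on $(\R/\Z)^2$ with frequencies of norm at most $Y'\geq1$, and $\nu$ is a positive measure, then
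$$ \int|F|^2\dd\nu\ll Y'^2\,\sup_\xi\nu\big(B(\xi,1/Y')\big)\int|F(\xi)|^2\dd\xi. $$
(Convolve $F$ with a de la Vall\'ee Poussin kernel and apply Cauchy--Schwarz.) Our $F$ has $\approx Y^{2\delta}$ distinct frequencies, all of norm $\lesssim Y$. So Lemma~\ref{lem:ball} gives $\int|F|^2\dd\nu_k\lesssim Y^{2+2\delta}$. By \eqref{eq:CS} and \eqref{eq:counts},
$$ I\lesssim\cZ^2Y^{2-2\delta}(QT)^{-\delta}=\cZ^2Q^{3-4\delta}T^{2-3\delta}. $$
This is \eqref{eq:goal2}, and Proposition~\ref{prop:minor} is proved.

\section{Proof of the theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:main}}

By Proposition~\ref{prop:threshold}, $\delta>3/4$. We claim that for $1\leq X\leq2^N$,
\begin{equation}\label{eq:dyadic}
\sum_q\psi(q/X)\big|r^\flat(q)-\fS(q)M^\flat(q)\big|\ll\cZ H^{-c}.
\end{equation}
If $\cE$ vanishes identically, this follows from Proposition~\ref{prop:major} and $\sum_{q\leq2X}d(q)\ll XN$. Otherwise \eqref{eq:X} holds, and the major arcs are disjoint because $H\leq\e^{\rho N}$. Hence
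$$ \psi(q/X)r^\flat(q)=\fS(q)G(q)+O\Big(\frac{d(q)\cZ}{XH}\Big)+\int_\fm\cE(\theta)e(-q\theta)\dd\theta. $$
By Cauchy--Schwarz and Parseval, the absolute values of the last integral, summed over $q\leq2X$, contribute $\ll(X\int_\fm|\cE|^2)^{1/2}$. So Proposition~\ref{prop:minor} gives \eqref{eq:dyadic}.

Multiplying by $X^\tau$ and summing over $X=1,2,4,\dotsc,2^N$, we obtain
$$ \sum_{q\leq2^N}q^\tau\big|r^\flat(q)-\fS(q)M^\flat(q)\big|\ll\lambda^N\e^{-cN}. $$
By \eqref{eq:words} and \eqref{eq:prune}, we may replace $r^\flat$ by $r_N$. By \eqref{eq:prune} and Proposition~\ref{prop:dominant}(ii), we have $M^\flat(q)-M_N(q)\ll q^{-1-\tau}\lambda^N\e^{-cN}$, so we may also replace $M^\flat$ by $M_N$. \qed

\subsection{Proof of Theorem~\ref{th:llt}}

Take $\tau=0$. Then $\Lambda(0)=\log2$, $V(0)=0$, $\Lambda'(0)=\alpha$ and $\Lambda''(0)=\sigma^2$. With $t=u/(\sigma\sqrt N)$,
$$ \frac{M_N(q)}{2^N}=\frac1{2\pi q\sigma\sqrt N}\int_{|u|\leq\eta\sigma\sqrt N}\Phi_N(u)\e^{-iux_q}\dd u,\qquad \Phi_N(u)=\e^{N(\Lambda(it)-\Lambda(0)-i\alpha t)+V(it)}. $$
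If $\eta$ is small, Taylor's formula gives real polynomials $Q_0=1,Q_1,\dotsc$ such that, on the range of integration,
$$ \Phi_N(u)=\e^{-u^2/2}\sum_{j=0}^kN^{-j/2}Q_j(iu)+R_N(u), $$
where $R_N$ and its first two derivatives are $O_k(N^{-(k+1)/2}\e^{-u^2/8})$. Define $P_j$ by $P_j(x)\e^{-x^2/2}=Q_j(-\frac{\rm d}{{\rm d}x})\e^{-x^2/2}$. Extend the integral of the main terms to $\R$, and integrate the remainder by parts twice when $|x_q|\geq1$. We find
$$ \frac{M_N(q)}{2^N}=\frac{\e^{-x_q^2/2}}{q\sigma\sqrt{2\pi N}}\sum_{j=0}^k\frac{P_j(x_q)}{N^{j/2}}+O_k\Big(\frac{N^{-(k+2)/2}}{q(1+x_q^2)}+\frac{\e^{-cN}}q\Big). $$
The error terms sum to $O_k(N^{-(k+1)/2})$ over $q\leq2^N$. The main terms have an exponentially small sum over $q>2^N$, since $\alpha<\log2$. Theorem~\ref{th:main} completes the proof. \qed

\subsection{Proof of Theorem~\ref{th:mult}}

By Proposition~\ref{prop:threshold} and compactness, we may assume that $|\tau_q-\tau_0|\leq\varepsilon$ for all $q\in[X,2X]$, where $\tau_0\in(-2,\tau_*)$ is fixed and $\varepsilon$ is as small as we please in terms of $\tau_0$. Since $\Lambda''(\tau_0)>0$, we can choose $\eta$ so that
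$$ \Re\Lambda(\tau+it)\leq\Lambda(\tau)-ct^2\qquad(|\tau-\tau_0|\leq\eta,\ |t|\leq\eta). $$
Let $M_N$ be the function of Theorem~\ref{th:main} for $\tau_0$ and $\eta$. By the definition of $\tau_q$,
\begin{equation}\label{eq:saddle}
\e^{N\Lambda(\tau)}q^{-\tau}=\e^{N\Lambda(\tau_q)}q^{-\tau_q}\e^{O(\varepsilon^2N)}\qquad(|\tau-\tau_0|\leq\varepsilon).
\end{equation}
Move the segment of integration to $\Re z=\tau_q$. By \eqref{eq:saddle}, the horizontal sides are exponentially smaller than the value at the saddle point $\tau_q$, if $\varepsilon$ is small. Laplace's method then shows that $\fS(q)M_N(q)$ equals the right side of \eqref{eq:mult}.

Using \eqref{eq:saddle} again, and $\fS(q)\gg1/N$, we deduce from Theorem~\ref{th:main} that
$$ \sum_{X\leq q\leq2X}\Big|\frac{r_N(q)}{\fS(q)M_N(q)}-1\Big|\ll XN^{3/2}\e^{(O(\varepsilon^2)-c)N}\ll X\e^{-cN/2}. $$
So at most $O(XN\e^{-cN/2})$ of the terms exceed $1/N$. \qed

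\section{The constant $\beta_*$}\label{sec:constant}

We prove Proposition~\ref{prop:threshold}. By \eqref{eq:KS} and Proposition~\ref{prop:dominant}(iii), we have $\delta'=-\Lambda\Lambda''/(2\Lambda'^2)<0$. For $\tau>-3/2$, the derivative of $\Lambda(\tau)/(\tau+\frac32)$ has the sign of $\frac34-\delta(\tau)$.

The integer moments satisfy linear recurrences, as is well known (see \cite{Stanley}). Indeed, $Z_N(j)$ is obtained by applying $N$ times the map $F\mapsto F(x+y,y)+F(x,x+y)$ to $(x+y)^j$, and evaluating at $(0,1)$. On symmetric forms of degree $j=2,3,4$, in the bases of monomial symmetric polynomials, this map has the positive matrices
$$ \begin{pmatrix}3&1\\4&2\end{pmatrix},\qquad\begin{pmatrix}3&2\\6&4\end{pmatrix},\qquad\begin{pmatrix}3&2&1\\8&5&2\\12&6&2\end{pmatrix}. $$
Their Perron eigenvalues give
$$ \e^{\Lambda(2)}=\frac{5+\sqrt{17}}2,\qquad \e^{\Lambda(3)}=7,\qquad \e^{\Lambda(4)}=\frac{11+\sqrt{113}}2. $$
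The values of $\Lambda(\tau)/(\tau+\frac32)$ at $\tau=2,3,4$ are therefore $0.43361\ldots$, $0.43242\ldots$ and $0.43289\ldots$. So this ratio has a unique minimizer $\tau_*$, which lies in $(2,4)$ and satisfies $\delta(\tau_*)=3/4$. It follows that $\beta_*=\Lambda'(\tau_*)<0.4325$. Since $\Lambda'$ is continuous and strictly increasing on $[-2,\infty)$ and vanishes at $-2$, it maps $(-2,\tau_*)$ bijectively onto $(0,\beta_*)$.

Finally, convexity gives
$$ 0.42824<\Lambda(3)-\Lambda(2)\leq\Lambda'(3)\leq\Lambda(4)-\Lambda(3)<0.43504. $$
Bounding $\Lambda$ on $[2,4]$ from below by its tangent at $3$, we get
$$ \beta_*\geq\min\Big(\frac{\log7-0.43504}{7/2},\ \frac{\log7+0.42824}{11/2}\Big)>0.4316. $$
This completes the proof. \qed

\end{document}
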